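\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\viol}{\operatorname{viol}}

\title{Incremental Minimum-Cost Flow in Almost-Linear Time\\ via Low-Congestion Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof that thresholded minimum-cost flow in incremental graphs can be solved deterministically in almost-linear time, a theorem of Chen-Kyng-Liu-Meierhans-Probst Gutenberg (STOC 2024). Our algorithm takes total time $m\cdot 2^{O(\log^{5/6}m)}$, which also improves the earlier bounds.

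Earlier proofs rest on dynamic distance oracles and dynamic spanners. We replace these by one static object: a family of closed walks that uses every edge only a few times and generates every circulation at small cost. After some edges are deleted, the walks that avoid them are still usable, and the pieces of the others form a small graph on which we recurse. The family is built by ball growing and by contracting stars. No expanders, low-stretch trees, oblivious routings or link-cut trees are needed.
\end{abstract}

\section{Introduction}

A directed graph is \emph{incremental} if its edges arrive one at a time. Cycle detection, $s$-$t$ shortest paths, bipartite matching and maximum flow in such graphs are all captured by the following problem of \cite{BLS23}.

\begin{definition}[Incremental thresholded min-cost flow]
The input is an incremental directed graph $G=(V,E)$ with capacities $u$ and costs $c$, a demand vector $d$, and a threshold $F$. After each insertion, the algorithm must say whether some flow $f$ with $0\le f\le u$ routes $d$ and has $c^\top f\le F$. At the first such time it must output such a flow.
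\end{definition}

The main theorem of Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{CKL24} solves this problem deterministically in time $m\cdot e^{O(\log^{167/168}m\log\log m)}$. We give a new proof, with a smaller bound.

\begin{theorem}[Incremental thresholded min-cost flow]\label{thm:main}
Suppose that $G$ receives at most $m$ edges, with capacities in $[1,U]$ and costs in $[-U,U]$, where $U\le m^{O(1)}$. For any demand $d$ and threshold $F$, a deterministic algorithm solves incremental thresholded min-cost flow in total time $m\cdot 2^{O(\log^{5/6}m)}$.
\end{theorem}

\begin{remark}
As usual, $|V|=O(m)$, and capacities, costs and demands are integers. The final rounding step in \cite{CKL24} presupposes integrality as well. Our algorithm computes only with $O(\log m)$-bit numbers.
\end{remark}

The $\ell_1$ interior point method (IPM) of \cite{CKL22} reduces min-cost flow to the \emph{dynamic min-ratio cycle} problem: in a changing graph with lengths and gradients, find a cycle whose ratio of gradient to length is approximately best. The data structures of \cite{CKL22,BCK23} solve this only for restricted update sequences. It was shown in \cite{BLS23} that a solution for arbitrary sequences extends the IPM to incremental graphs, and \cite{CKL24} supplied one. It starts from the dynamic shortest paths toolbox of \cite{KMP24}, and adds dynamic neighborhood covers, an oblivious routing, portal routing and a new dynamic spanner.

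The simplest previous proof we know is that of Kyng, Meierhans, Probst Gutenberg and Sulser \cite{KMPS26}, with time $m\cdot e^{O(\log^{20/21}m\log\log m)}$. It extracts cycles directly from the distance oracle of \cite{KMP24}. It therefore still needs the machinery of that oracle: dynamic pivots and balls, low-stretch forests, core graphs, and a spanner maintained under vertex splits. The dual approach of \cite{BCK24}, also used in \cite{LW26}, treats static and decremental graphs and relies on dynamic tree cut sparsifiers. Our proof uses none of these results. Beyond textbook facts, it needs only heavy-path decomposition.

\subsection{Paper Organization}

Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:dynamic} derives the dynamic data structure from a static theorem. Section~\ref{sec:static} proves that theorem from a lemma on spanners, which is proved in Section~\ref{sec:spanner}. Section~\ref{sec:ipm} gives the IPM and completes the proof of Theorem~\ref{thm:main}.

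\subsection{Applications}

The black-box reductions in \cite{CKL24} inherit our bound. Unit capacities, costs $-1$, demand $0$ and $F=-1$ give incremental cycle detection. For positive costs, $O(\epsilon^{-1}\log m)$ geometrically spaced thresholds give $(1+\epsilon)$-approximate incremental min-cost flow and $s$-$t$ shortest path. The algorithm of \cite{CKL24} for strongly connected components modifies their IPM, and we do not treat it here.

\subsection{Overview}\label{sec:overview}

\paragraph{Generating cycles with low congestion.}
Suppose that every circulation is a linear combination of closed walks from a family $\cC$, with only a small increase in total length. By averaging, the best member of $\cC$ is an approximate min-ratio cycle, whatever the gradients are. Suppose also that each edge lies on few members of $\cC$, and now delete some edges. Take a circulation of the remaining graph and expand it over $\cC$. Some walks in the expansion use deleted edges, but their contributions on these edges must cancel. So these walks add up to a circulation on their own surviving \emph{pieces}. Each deletion creates few pieces. We regard the pieces as the edges of a small graph, and recurse on it. Nothing is ever repaired. Insertions are handled by adding the new edge, and a few tree paths from its ends, to the small graph.

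\paragraph{Constructing the family.}
An induction over distance scales shows that it suffices to generate the cycles formed by a low-diameter tree and a set of chords. These cycles may all cross the same tree edge. To avoid this, we sort the chord ends along the tree, cut the list into blocks, and compute a spanner with low congestion on the blocks. The spanner expresses most chords through a few others, and we repeat on those. The spanner itself comes from contracting stars and recursing on batches of edges. A star is retired once it has been used too often.

\paragraph{Sources of the ideas.}
Cycle bases with low congestion were constructed in \cite{FH21,Kna26}, and were applied to connectivity labels under edge failures in \cite{LPS26}. The principle that a failure involves only a few basis cycles belongs to that line of work. Here we must also control lengths, and build the family in almost-linear time. Covers at all scales, and the reduction to tree cycles, appear in \cite{RGH22,CKL24}. Cutting a tree into pieces that meet few off-tree edges goes back to \cite{ST04}. Spanners with low-congestion embeddings were built from expanders in \cite{CKL22,BCK23}. Our recursion for them is modeled on algorithms for short cycle decomposition \cite{LSY19,PY19}. Periodic rebuilding of levels is standard, see \cite{FGNS23,KMP24}. The IPM is a variant of those in \cite{CKL22,BLS23}, and its barrier resembles the energy function of \cite{LW26}. To our knowledge, the new parts are the recursion on pieces (Lemma~\ref{lem:level}) and the static construction that supports it (Theorem~\ref{thm:static}).

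\section{Preliminaries}\label{sec:prelims}

\paragraph{Graphs and walks.}
Graphs may have loops and parallel edges, and $\log$ is binary. Edges have positive lengths $\ell$, and a walk may traverse an edge in either direction. For a walk $P$, let $\ell(P)$ be its length, counting repetitions. Let $\one_P\in\mathbb{Z}^E$ record, for each edge, its forward traversals minus its backward traversals. The \emph{congestion} of a family of walks is the largest total number of traversals of one edge, in either direction. A closed walk with $t$ edges makes $t$ \emph{visits} to vertices. We write $B(v,r)$ for the closed ball of radius $r$ around $v$, and $T[x,y]$ for the path from $x$ to $y$ in a tree $T$. Note that $\one_{T[x,y]}+\one_{T[y,z]}=\one_{T[x,z]}$.

\paragraph{Circulations.}
For $x\in\mathbb{R}^E$ and a family $\cC$ of closed walks, define
\[
\|x\|_\ell=\sum_e \ell(e)|x(e)|,\qquad
\|x\|_\cC=\min\Big\{\sum_{C\in\cC}|a_C|\,\ell(C)\ :\ x=\sum_{C\in\cC}a_C\one_C\Big\},
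\]
with $\min\emptyset=\infty$. Both satisfy the triangle inequality. Every circulation $\Delta$ can be written as $\sum_Z a_Z\one_Z$ over simple cycles $Z$, with $\sum_Z|a_Z|\ell(Z)=\|\Delta\|_\ell$.

\begin{fact}[Segments]\label{fact:segments}
In a tree with $n$ vertices, one can find in time $O(n\log n)$ a family of paths, called \emph{segments}, with congestion $O(\log n)$, such that every path in the tree is a concatenation of $O(\log^2 n)$ segments, possibly reversed.
\end{fact}
\begin{proof}
Heavy-path decomposition \cite{ST83} partitions the edges into paths so that every tree path consists of $O(\log n)$ subpaths of them. Take the dyadic intervals of these paths.
\end{proof}

\section{Dynamic Min-Ratio Cycle}\label{sec:dynamic}

Our data structure stores long walks implicitly, as follows.

\begin{definition}[Link]
A \emph{link} is either an edge of $G$, or the concatenation of two earlier links, each possibly reversed, which are called its \emph{halves}.
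\end{definition}

A link is thus a walk in $G$. Its ends, its length and its total gradient or cost are computed from its halves in constant time. An edge that is deleted and inserted again counts as a different edge.

\begin{theorem}[Dynamic generating cycles]\label{thm:dynamic}
Let $G$ start empty and undergo edge insertions and deletions, with at most $m$ edges at any time and lengths between $m^{-O(1)}$ and $m^{O(1)}$. For some $\kappa=2^{O(\log^{5/6}m)}$, a deterministic data structure explicitly maintains a set $\cL$ of links, which contains $E(G)$ and is closed under taking halves, and a set $\cC\subseteq\cL$ of closed walks, such that:
\begin{enumerate}
\item $\cL$ has congestion at most $\kappa$;
\item every circulation $\Delta$ of $G$ satisfies $\|\Delta\|_\cC\le\kappa\|\Delta\|_\ell$.
\end{enumerate}
The first $t$ updates take total time at most $\kappa t$.
\end{theorem}

This solves dynamic min-ratio cycle. Indeed, for all gradients $g\in\mathbb{R}^E$ and circulations $\Delta\ne0$, the second property gives
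\begin{equation}\label{eq:ratio}
\max_{C\in\cC}\frac{|g^\top\one_C|}{\ell(C)}\ \ge\ \frac1\kappa\cdot\frac{|g^\top\Delta|}{\|\Delta\|_\ell}.
\end{equation}
We derive Theorem~\ref{thm:dynamic} from the following static result, proved in Section~\ref{sec:static}.

\begin{theorem}[Static generating cycles]\label{thm:static}
Let $G$ have at most $M$ edges, lengths in $[1,M]$ and no isolated vertices. For some $\gamma=2^{O(\log^{2/3}M)}$, one can compute deterministically in time $\gamma|E|$ a family $\cC$ of closed walks, a family $\cS$ of paths, and for each vertex $v$ a set $\cS(v)\subseteq\cS$ of size at most $\gamma$, such that:
\begin{enumerate}
\item $\cC\cup\cS$ has congestion at most $\gamma$;
\item for every simple path or simple cycle $P$ from $x$ to $y$, there is a walk $Q$ from $x$ to $y$ with
\[
\ell(Q)+\|\one_P-\one_Q\|_\cC\le\gamma\,\ell(P),
\]
where $Q$ is a concatenation of possibly reversed members of $\cS(x)\cup\cS(y)$, and $Q$ is empty if $x=y$.
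\end{enumerate}
\end{theorem}

\paragraph{Algorithm.}
Scale the lengths into $[1,W]$, where $W=m^{O(1)}$, and assume that $m$ exceeds a large constant. Put $M=m^2W$, $D=\lceil\log^{1/6}m\rceil$ and $K=\lceil m^{1/D}\rceil$. We maintain graphs $G_0=G,G_1,\dots,G_{D+1}$. The edges of $G_i$ are links, each joining its two ends and having its own length. A link is \emph{dead} if it contains an edge that has been deleted from $G$, and \emph{alive} otherwise.

To \emph{rebuild} level $i$, discard the links created by its previous rebuild, take a snapshot $\hG_i$ of $G_i$ without isolated vertices, and apply Theorem~\ref{thm:static} to it. This gives $\cC_i$, $\cS_i$ and the sets $\cS_i(v)$. Turn each walk of $\cC_i\cup\cS_i$ into a link by cutting it in the middle recursively, down to single edges of $\hG_i$. Let $\cL_i$ consist of the links so created and the edges of $\hG_i$.

Call an edge of $G_i$ \emph{new} if it is not in $\hG_i$. Until the next rebuild, $G_{i+1}$ consists of:
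\begin{enumerate}
\item[(a)] the new edges of $G_i$;
\item[(b)] the alive members of $\cS_i(v)$, for each vertex $v$ of $\hG_i$ that has been an end of a new edge since the rebuild;
\item[(c)] the alive halves of the dead links in $\cL_i\setminus E(\hG_i)$.
\end{enumerate}
In particular, $G_{i+1}$ is empty right after the rebuild.

Initially everything is empty. On the $t$-th update, we first bring $G_1,G_2,\dots$ up to date. Then we rebuild, in increasing order, every level $i\in\{0,\dots,D\}$ for which $K^{D-i}$ divides $t$. So a rebuild of one level is followed by rebuilds of all deeper levels, and $G_{D+1}$ is empty after every update. We let $\cL$ be the alive links of $E(G)\cup\bigcup_i\cL_i$, and $\cC$ the alive members of $\bigcup_i\cC_i$. The set $\cL$ is closed under taking halves.

By induction on $i$, between rebuilds of level $i$, an edge leaves $G_i$ only by dying. Hence an edge of $\hG_i$ belongs to $G_i$ exactly when it is alive.

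\paragraph{Correctness.}
The next lemma is the core of the proof. A flow on links is read as a flow in $G$ by sending it along the corresponding walks.

\begin{lemma}[One level]\label{lem:level}
For every circulation $\Delta$ of $G_i$, there are a circulation $\Delta'$ of $G_{i+1}$ and coefficients $a_C$ for the alive $C\in\cC_i$ such that, as flows in $G$,
\[
\Delta=\Delta'+\sum_C a_C\one_C,\qquad\text{and}\qquad
\|\Delta'\|_\ell+\sum_C|a_C|\ell(C)\le\gamma\|\Delta\|_\ell .
\]
Here the norms of $\Delta$ and $\Delta'$ are taken in $G_i$ and $G_{i+1}$.
\end{lemma}
\begin{proof}
We may assume that $\Delta=\one_Z$ for a simple cycle $Z$ of $G_i$. We work with walks and vectors in the graph $\hG_i\cup G_i$. If $Z$ has no new edge, it is a cycle of $\hG_i$. Otherwise its new edges cut it into simple paths of $\hG_i$, whose ends are ends of new edges. Applying Theorem~\ref{thm:static} to this cycle or to these paths gives
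\begin{equation}\label{eq:expand}
\one_Z=\sum_s a_s\one_s,\qquad \sum_s|a_s|\ell(s)\le\gamma\,\ell(Z).
\end{equation}
Each $s$ is a new edge, a member of $\cS_i(v)$ for a vertex $v$ as in (b), or a member of $\cC_i$. Some of these may be dead.

As long as some term $s$ is dead and is not an edge of $\hG_i$, replace it by its two halves, with the appropriate signs. This preserves \eqref{eq:expand}, because the lengths of the halves add up to $\ell(s)$. By rules (a)--(c), every term is now
\begin{center}
(i) an alive member of $\cC_i$,\quad (ii) an edge of $G_{i+1}$,\quad or\quad (iii) a dead edge of $\hG_i$.
\end{center}
Neither $Z$ nor any term of type (i) or (ii) uses a dead edge. So the terms of type (iii) sum to zero, and we drop them. The terms of type (ii) define a flow $\Delta'$ on $G_{i+1}$. It is a circulation, since it differs from $\one_Z$ by a combination of closed walks.
\end{proof}

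\paragraph{Congestion and runtime.}
We first bound the cost of a single level.

\begin{claim}\label{clm:level}
For some $\Gamma=\gamma\log^{O(1)}M$, the following hold for each level $i$.
\begin{enumerate}
\item As walks in $\hG_i$, the links of $\cL_i$ have congestion at most $\Gamma-1$.
\item A rebuild takes time at most $\Gamma(1+|E(G_i)|)$.
\item Between rebuilds, each insertion or deletion in $G_i$ causes at most $\Gamma$ insertions and deletions in $G_{i+1}$, which are found in time $\Gamma$.
\end{enumerate}
\end{claim}
\begin{proof}
A walk in $\cC_i\cup\cS_i$ has at most $\gamma M$ edges, so the halving has depth $O(\log M)$. This gives the first two items. With each edge of $\hG_i$ we store the $O(\gamma\log M)$ links of $\cL_i$ that contain it. Deleting this edge kills only those links. Each of them leaves $G_{i+1}$ if it was there, and adds at most two halves. Deleting a new edge causes one deletion. An insertion causes at most $1+2\gamma$ insertions, by (a) and (b).
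\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
Let $\cA_i$ be the alive links of $E(G)\cup\cL_0\cup\dots\cup\cL_{i-1}$, so that $E(G_i)\subseteq\cA_i$. The alive links of $\cL_i$ use only edges of $G_i$, each at most $\Gamma-1$ times in total. By induction, $\cA_i$ has congestion at most $\Gamma^i$ in $G$. Thus $\cL=\cA_{D+1}$ has congestion at most $\Gamma^{D+1}=2^{O(\log^{5/6}m)}\le m$. The same induction shows that $G_i$ has at most $\Gamma^im\le M$ edges, each of length at most $\Gamma^imW\le M$. So every application of Theorem~\ref{thm:static} is legal.

Since $G_{D+1}$ is empty, applying Lemma~\ref{lem:level} for $i=0,\dots,D$ gives $\|\Delta\|_\cC\le\gamma^{D+1}\|\Delta\|_\ell$.

An update to $G$ causes at most $\Gamma^i$ changes to $G_i$, so it is propagated in time $O(\Gamma^{D+1})$. For $i\ge1$, the graph $G_i$ was empty at most $K^{D-i+1}$ updates ago. Hence $|E(G_i)|\le\Gamma^iK^{D-i+1}$, which also holds for $i=0$. Level $i$ is rebuilt once per $K^{D-i}$ updates, at amortized cost $O(K\Gamma^{i+1})$. Discarding links is charged to their creation. The theorem follows with $\kappa=O(K\Gamma^{D+1})$.
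\end{proof}

\section{Generating Cycles with Low Congestion}\label{sec:static}

In this section we prove Theorem~\ref{thm:static}. We may assume that $M$ exceeds a large constant. We use the following lemma about unweighted graphs, proved in Section~\ref{sec:spanner}.

\begin{lemma}[Low-congestion spanner]\label{lem:spanner}
Let $b\ge2$ and $j\ge0$ be integers. Let $J$ be a graph on $n<b^j$ vertices, each incident to at most $b^2$ edges. In time $O(5^jb^3n)$, one can deterministically compute a set $H\subseteq E(J)$ and a closed walk $Z_e$ for each $e\in E(J)\setminus H$, such that:
\begin{enumerate}
\item $|H|\le5^jbn$;
\item $Z_e$ has at most $5^j$ edges, traverses $e$ once, and otherwise uses only edges of $H$;
\item the walks $Z_e$ together visit each vertex at most $5^jb^4$ times.
\end{enumerate}
\end{lemma}

\subsection{One Tree and Its Chords}

Let $T$ be a tree in $G$. A \emph{chord} of $T$ is a nonempty walk $s$ in $G$ whose ends $x,y$ lie in $T$. We write $z_s=\one_s-\one_{T[x,y]}$ for the circulation that it closes.

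\begin{lemma}[Chords]\label{lem:chords}
Let $T$ have diameter at most $R$, and fix at most $M^2$ chords, each of length at most $R$. For some $\lambda=2^{O(\log^{2/3}M)}$, one can compute a family $\cC_T$ of closed walks, each a concatenation of possibly reversed chords and paths of $T$, such that:
\begin{enumerate}
\item each chord is used at most $\lambda$ times, and the paths of $T$ have congestion at most $\lambda$;
\item $\|z_s\|_{\cC_T}\le\lambda R$ for each chord $s$.
\end{enumerate}
The time is at most $\lambda$ times the total size of $T$ and the chords.
\end{lemma}
\begin{proof}
Let $j=\lceil\log^{1/3}M\rceil\ge3$ and $b=2^{2j^2}$. Then $b^j\ge M^2$ and $\sqrt b\ge3\cdot5^j$. We remove chords in rounds.

\emph{One round.} Suppose that $N\ge b^2$ chords remain. Sort their $2N$ ends by a preorder of $T$, and cut the list into $n\le3N/b^2<b^j$ consecutive \emph{blocks} of at most $b^2$ ends each. Let $J$ have a vertex for each block and an edge for each remaining chord. Apply Lemma~\ref{lem:spanner} to $J$. For $s\notin H$, the walk $Z_s$ is a cyclic sequence of chords, each ending in the block where the next one starts. Join consecutive chords by paths of $T$, and add the resulting closed walk $C_s$ to $\cC_T$. Keep only the chords in $H$. Their number is at most $5^jbn\le N/\sqrt b$.

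After at most $2j$ rounds, fewer than $b^2$ chords remain. For each of them, say $s$ from $x$ to $y$, add to $\cC_T$ the walk $s$ followed by $T[y,x]$.

\emph{Congestion.} In one round, each block is visited at most $5^jb^4$ times. So each chord is used at most $2\cdot5^jb^4$ times. Each visit gives one tree path, between two ends in the visited block. The ends below a given tree edge are consecutive in the sorted list, so at most two blocks have ends on both sides of that edge. Hence the tree paths of one round have congestion at most $2\cdot5^jb^4$. The last step adds at most $b^2$.

\emph{Generation.} We have $\ell(C_s)\le2\cdot5^jR$. Replacing every chord of $C_s$ by the tree path between its ends gives a closed walk in $T$, whose vector is zero. Therefore $\one_{C_s}$ equals $\pm z_s$ plus fewer than $5^j$ terms $\pm z_{s'}$ with $s'\in H$. It follows that
\[
\|z_s\|_{\cC_T}\le2\cdot5^jR+5^j\max_{s'\in H}\|z_{s'}\|_{\cC_T}.
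\]
The chords that survive all rounds have $\|z_s\|_{\cC_T}\le2R$. Going backwards through the rounds, every chord has $\|z_s\|_{\cC_T}\le2(2\cdot5^j)^{2j}R$.

Both bounds are $2^{O(j^2)}$, as required. A tree path is listed in time proportional to its number of edges by climbing from its ends, so the time bound follows as well.
\end{proof}

\subsection{From Trees to Graphs}

The trees come from a static sparse neighborhood cover \cite{ABCP98}. We include the short proof.

\begin{lemma}[Cover]\label{lem:cover}
Given $r>0$, one can compute in time $|E|\log^{O(1)}M$ a family of rooted trees in $G$, each of weighted depth $O(r\log M)$, such that every vertex $v$ lies in $O(\log M)$ trees and is assigned a tree that contains $B(v,r)$.
\end{lemma}
\begin{proof}
We proceed in rounds. A round starts with $G'=G$, and with all unassigned vertices \emph{eligible}. Write $B'$ for balls in $G'$, and call the sum of the $G$-degrees of a vertex set its volume.

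While there is an eligible vertex $v$, run Dijkstra's algorithm from $v$ in $G'$. Stop at the least $\rho\in\{0,2r,4r,\dots\}$ for which $B'(v,\rho+2r)$ has at most twice the volume, and at most twice as many eligible vertices, as $B'(v,\rho)$. Both quantities lie in $[1,2M]$, so $\rho=O(r\log M)$. Output the shortest path tree on $B'(v,\rho+r)$, and assign it to the eligible vertices of $B'(v,\rho)$. Make all of $B'(v,\rho+2r)$ ineligible, and delete the vertices of the tree from $G'$.

By induction, the ball $B(x,r)$ of an eligible vertex $x$ contains no deleted vertex, so it equals $B'(x,r)$. Thus the assignments are valid. The trees of one round are disjoint, and each search explores at most twice the volume that it deletes. A round assigns at least half of the unassigned vertices, so there are $O(\log M)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
\emph{Construction.} Let $\beta=\Theta(\log M)$ be a sufficiently large integer, and let $I$ be least with $\beta^I>M^2$. For $0\le i\le I$, apply Lemma~\ref{lem:cover} with $r=2\beta^i$. This gives a family $\cT_i$ of trees of depth at most $\beta^{i+1}/2$, and for each $v$ a tree $T_i(v)\in\cT_i$ containing $B(v,2\beta^i)$.

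Let $\cS$ consist of the segments (Fact~\ref{fact:segments}) of all these trees. Let $\cS(v)$ consist of the segments that make up the path from $v$ to the root, in each tree containing $v$. The chords chosen for $T\in\cT_i$ are all edges of $G$ and all members of $\cS$ that have length at most $\beta^i$ and both ends in $T$. Apply Lemma~\ref{lem:chords} to $T$ with $R=\beta^{i+1}$, and let $\cC$ be the union of the families $\cC_T$.

\emph{Congestion and time.} Each vertex lies in $O(\log^2M)$ trees. Hence $|\cS(v)|=O(\log^4M)$, and $\cS$ has congestion $O(\log^3M)$. In particular, a tree has at most $M^2$ chords. An edge or segment is a chord only of trees that contain its ends. So $\cC$ has congestion $O(\lambda\log^5M)$, and the time is $|E|\lambda\log^{O(1)}M$.

\emph{Generation.} We claim that for some $\sigma=O(\lambda\beta^2\log^2M)$, every walk $P$ from $x$ to $y$ with $\ell(P)<\beta^i$ satisfies
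\begin{equation}\label{eq:scales}
\|\one_P-\one_{T[x,y]}\|_\cC\le i\sigma\beta^i,\qquad\text{where }T=T_i(x).
\end{equation}
For $i=0$ the walk is empty. For $i\ge1$, repeatedly cut from $P$ its longest prefix of length less than $\beta^{i-1}$, and then the next edge, if there is one. A prefix and its next edge have total length at least $\beta^{i-1}$. So $P$ splits into at most $\beta$ short walks and fewer than $\beta$ single edges.

Replace each short walk, from $x'$ to $y'$, by the path $T_{i-1}(x')[x',y']$. By induction, this changes $\one_P$ by at most $\beta\cdot(i-1)\sigma\beta^{i-1}$ in $\|\cdot\|_\cC$. Each such path has length at most $\beta^i$, and so stays inside $B(x,2\beta^i)\subseteq V(T)$. Its segments are therefore among the chords chosen for $T$, and so are the single edges.

We now have a walk from $x$ to $y$ made of $O(\beta\log^2M)$ chords of $T$. Replace each chord by the path of $T$ between its ends. By Lemma~\ref{lem:chords}, each replacement costs at most $\lambda\beta^{i+1}$, which totals at most $\sigma\beta^i$. The resulting vector is $\one_{T[x,y]}$. This proves \eqref{eq:scales}.

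Finally, let $P$ be a nonempty simple path or cycle, and let $i$ be least with $\ell(P)<\beta^i$. Then $i\le I$ and $\beta^i\le\beta\ell(P)$. If $x=y$, let $Q$ be empty. Otherwise let $Q$ go from $x$ to the root of $T=T_i(x)$ and then to $y$. In both cases $\one_Q=\one_{T[x,y]}$, and
\[
\ell(Q)+\|\one_P-\one_Q\|_\cC\le\beta^{i+1}+I\sigma\beta^i\le(\beta^2+I\sigma\beta)\,\ell(P).
\]
So $\gamma=\lambda\log^{O(1)}M$ suffices.
\end{proof}

\section{Low-Congestion Spanner}\label{sec:spanner}

In this section we prove Lemma~\ref{lem:spanner}, by induction on $j$. For $j=0$ the graph is empty, so let $j\ge1$.

\paragraph{Algorithm.} Start with $H=\emptyset$.
\begin{enumerate}
\item \underline{Stars:} Scan the vertices once. If the current vertex has at least $b$ distinct neighbors, other than itself, that are not yet in a group, form a \emph{group} from $b$ of them and make the current vertex its \emph{hub}. Add to $H$ all edges incident to hubs. There are at most $n/b$ groups. Each vertex belongs to at most one group and is the hub of at most one group.

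\item \underline{Leftovers:} For each remaining loop $e$, let $Z_e=e$. Divide the other remaining edges that have an ungrouped end into classes of parallel edges. Add one edge $e'$ of each class to $H$. For each other edge $e$ of the class, let $Z_e$ consist of $e$ and $e'$.

\item \underline{Batches:} All edges still remaining have both ends in groups. Contract each group to a vertex, which is then incident to at most $b^3$ edges. Distribute the edges greedily into $2b$ batches, so that each group is incident to at most $b^2$ edges of any batch. This succeeds because, when an edge is placed, each of its ends has filled at most $b-1$ batches.

\item \underline{Recursion:} Process the batches in order. Call a group \emph{retired} once the walks returned by the recursive calls so far have visited it at least $\tau=5^{j-1}b^4$ times. Add to $H$ the edges of the current batch that touch a retired group. Recurse on the rest of the batch, as a graph on at most $n/b<b^{j-1}$ groups, and add the returned edge set to $H$. Lift each returned walk to $J$: whenever it enters and leaves a group at different vertices, insert the two-edge path between them through the hub.
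\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:spanner}]
\emph{Walks.} Hub edges lie in $H$, and lifting at most triples the number of edges. So the second property holds.

\emph{Size.} Step 1 adds at most $(n/b)b^2=bn$ edges. A vertex that is not a hub has fewer than $b$ ungrouped neighbors, so Step 2 has at most $bn$ classes. The recursive calls return at most $nb^2$ walks, each making at most $5^{j-1}$ visits. Hence at most $5^{j-1}nb^2/\tau=n/b^2$ groups retire, and they account for at most $bn$ edges. Including the $2b$ recursive calls,
\[
|H|\le3bn+2b\cdot5^{j-1}b\cdot\frac nb\le5^jbn.
\]

\emph{Visits.} One recursive call visits a group at most $\tau$ times, and no call visits a group that is already retired. So each group is visited at most $2\tau$ times in total. A visit to a group lifts to at most one visit to each of its members and to its hub. Thus the lifted walks visit a vertex at most $4\tau$ times. The walks of Step 2 visit it at most $b^2\le\tau$ times. The total is at most $5\tau=5^jb^4$.

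\emph{Time.} Outside the recursion we spend $O(b^3n+5^jb^2n)$ time. The $2b$ recursive calls have at most $n/b$ vertices each. As $2<5$, the recurrence solves to $O(5^jb^3n)$.
\end{proof}

\section{Minimum Cost Flow IPM}\label{sec:ipm}

It remains to derive Theorem~\ref{thm:main} from Theorem~\ref{thm:dynamic}.

\subsection{The Potential}

\paragraph{A starting flow.}
Optimal flows can be taken integral, so we may round $F$ down. We may also assume that $d$ sums to zero, that $|d(v)|\le mU$ for all $v$, and that $|F|\le mU^2$. In the other cases, either the answer is always negative or $F$ can be lowered to $mU^2$.

Add a new vertex. Join it to each $v$ with $d(v)\ne0$ by an edge of capacity $|d(v)|$ and cost $2mU^2+1$, oriented so that saturating these edges routes $d$. This is our starting flow. An integral feasible flow that uses an added edge costs more than $F$, so the answers do not change. From now on, $m$ counts the added edges too, and the integer $U=m^{O(1)}$ bounds all capacities, all absolute costs and $|F|$.

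\paragraph{Barrier.}
Let $\delta=m^{-O(1)}$ be at most $1/2$; we fix it in Lemma~\ref{lem:steps}. For real $x$, put
\[
w(x)=\frac1{\max(x,\delta)},\qquad \psi(x)=\int_x^1w(y)\,dy .
\]
So $\psi(x)=\ln(1/x)$ for $x\ge\delta$, and $\psi(x)=\ln(1/\delta)+1-x/\delta$ for $x\le\delta$. Each edge has two \emph{slacks}, $x_e^-=f(e)$ and $x_e^+=u(e)-f(e)$. For a parameter $\mu>0$, define
\[
\Psi(f)=\sum_e\big(\psi(x_e^-)+\psi(x_e^+)\big),\qquad
\Phi(f)=\frac{c^\top f-F}{\mu}+\Psi(f).
\]
Our flow always routes $d$, but its slacks may be slightly negative. Let $\viol(f)$ be the sum over all edges of the distance from $f(e)$ to $[0,u(e)]$. Then
\begin{equation}\label{eq:viol}
\Psi(f)\ge\frac{\viol(f)}{2\delta}-2m\ln U .
\end{equation}
Indeed, an edge at distance $0$ contributes at least $-2\ln U$. An edge at distance $v>0$ contributes at least $v/\delta-\ln(U+v)\ge v/(2\delta)-\ln U$.

\subsection{Algorithm}

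We run the data structure of Theorem~\ref{thm:dynamic} with lengths in $[1/U,4/\delta]$. Take $\kappa$ to be a power of two, and put $q=1/\kappa$ and $\epsilon=1/(16\kappa^2)$.

\paragraph{Lengths and gradients.}
Each edge $e$ has a recorded flow $\bar f(e)$, with slacks $\bar x_e^\pm$. When $e$ is inserted into the data structure, we choose dyadic $O(\log m)$-bit numbers $\bar w_e^\pm$ between $w(\bar x_e^\pm)$ and $(1+q/4)w(\bar x_e^\pm)$, and set
\[
\ell(e)=\bar w_e^-+\bar w_e^+,\qquad g(e)=\frac{c(e)}\mu-\bar w_e^-+\bar w_e^+ .
\]
One of the slacks is at most $U/2$, so $\ell(e)$ lies in the stated range.

\paragraph{Lazy flow.}
Each link $s\in\cL$ has a \emph{buffer} $h(s)$, initially $0$. The current flow is
\[
f=\bar f+\sum_{s\in\cL}h(s)\one_s .
\]
A link is \emph{full} if $|h(s)|\ell(s)\ge\epsilon$. We use two operations, neither of which changes $f$.
\begin{itemize}
\item To \emph{flush} a link that is not an edge of $G$, add its buffer to the buffers of its halves, with the appropriate signs, and set it to $0$. Whenever links leave $\cL$, we flush them, each before its halves.
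\item To \emph{refresh} an edge $e$, delete it from the data structure. Move its buffer, and all flow flushed into it by this deletion, to $\bar f(e)$. Now $\bar f(e)=f(e)$. Insert $e$ again, with a new length and gradient.
\end{itemize}

\begin{algorithm}[ht]
\caption{\textsc{MinCostFlow}}\label{alg:ipm}
Let $\bar f$ be the starting flow and $\mu$ a power of two in $[2mU^2,4mU^2]$. Insert the initial edges.\\
\While{true}{
  \lWhile{some link is full}{flush it, or refresh it if it is an edge of $G$}\label{ln:settle}
  \uIf{$c^\top f-F\le1/2$}{round $f$ (Lemma~\ref{lem:round}), output the result and stop}
  \uElseIf{$c^\top f-F\le8m\mu$}{halve $\mu$ and refresh every edge}
  \uElseIf{some $C\in\cC$ has $|g^\top\one_C|\ge q\,\ell(C)$}{
    \emph{step:} subtract $\eta\cdot\operatorname{sign}(g^\top\one_C)$ from $h(C)$, where $\eta$ is the power of two with $\epsilon/2<\eta\,\ell(C)\le\epsilon$}
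  \Else{answer ``no'', then read the next edge and insert it with flow $0$}
}
\end{algorithm}

The length, gradient and cost of a link never change. So we can maintain $c^\top f$, the list of full links and the list of cycles that qualify for a step in constant time per change. The potential is never evaluated.

\subsection{Analysis}

\begin{claim}[Stability]\label{clm:stable}
After Line~\ref{ln:settle}, and at every flow on the line segment traversed by a step, each slack $x$ and its stored weight $\bar w$ satisfy $|w(x)-\bar w|\le q\bar w/2$.
\end{claim}
\begin{proof}
At these times, every link has $|h(s)|\ell(s)\le2\epsilon$. A link through $e$ has length at least $\ell(e)$, and $\cL$ has congestion at most $\kappa$. Hence $\ell(e)|f(e)-\bar f(e)|\le2\epsilon\kappa=q/8$. As $\ell(e)\ge w(\bar x)$, we get $|x-\bar x|\le(q/8)\max(\bar x,\delta)$, and so $|w(x)-w(\bar x)|\le qw(\bar x)/4$. The claim follows from the choice of $\bar w$.
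\end{proof}

\begin{lemma}[Negative answers]\label{lem:no}
When Algorithm~\ref{alg:ipm} answers ``no'', there is no feasible flow of cost at most $F$.
\end{lemma}
\begin{proof}
Suppose that $f^*$ is such a flow, with slacks $x^*\ge0$. Let $\Delta=f^*-f$, a circulation. Summing over the at most $2m$ slacks,
\[
g^\top\Delta+\|\Delta\|_\ell=\frac{c^\top\Delta}\mu+\sum\bar w\,\big(x-x^*+|x-x^*|\big).
\]
By Claim~\ref{clm:stable}, $\bar w\le2w(x)$, so each summand is at most $4w(x)\max(x,0)\le4$. Also $c^\top\Delta\le F-c^\top f<-8m\mu$. Hence $g^\top\Delta<-\|\Delta\|_\ell$. By \eqref{eq:ratio}, some cycle qualifies for a step, a contradiction.
\end{proof}

\begin{lemma}[Progress]\label{lem:steps}
Let $\Lambda=4mU^2$. For a suitable $\delta=m^{-O(1)}$, the algorithm halves $\mu$ at most $O(\log m)$ times and makes $O(\kappa^3m\log m)$ steps. When it rounds $f$, we have $\Lambda\viol(f)<1/2$.
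\end{lemma}
\begin{proof}
We halve $\mu$ only if $8m\mu>1/2$, hence $O(\log m)$ times. Each halving raises $\Phi$ by at most $8m$. The first term of $\Phi$ starts at no more than $1$. Each edge enters with slacks $0$ and $u(e)\ge1$, and so adds at most $\ln(1/\delta)+1$. Thus the initial value of $\Phi$ and all these increases sum to at most some $A=O(m\log(m/\delta))$.

During a step, Claim~\ref{clm:stable} gives $|\nabla\Phi(f)(e)-g(e)|\le q\ell(e)/2$ for all $e$. So the step lowers $\Phi$ by at least $\eta\cdot q\ell(C)/2\ge q\epsilon/4$. Before each step $c^\top f>F$, and then $-2m\ln U\le\Psi\le\Phi\le A$ by \eqref{eq:viol}. This bounds the number of steps by $O(A/(q\epsilon))$.

Only steps change the cost. So the flow that is rounded is either the starting flow, which is feasible, or the result of a step from a flow with $\Psi\le A$. During that step $|\nabla\Psi(f)(e)|\le2\ell(e)$, so $\Psi$ grows by at most $2\epsilon\le1$. Now \eqref{eq:viol} gives $\viol(f)=O(\delta m\log(m/\delta))$. A small enough inverse polynomial $\delta$ makes this less than $1/(2\Lambda)$.
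\end{proof}

The next lemma is the bit-by-bit rounding of \cite{Coh95}, applied to a penalized cost.

\begin{lemma}[Rounding]\label{lem:round}
From the final flow $f$, one can compute in time $O(m\log m)$ an integral feasible flow that routes $d$ at cost at most $F$.
\end{lemma}
\begin{proof}
Put $\hat c(f)=c^\top f+\Lambda\viol(f)$, so that $\hat c(f)<F+1$. This is a sum over edges of functions that are linear between consecutive integers. Every step size is a power of two and at least $m^{-O(1)}$, since $\ell(C)\le4\kappa m/\delta$. So all entries of $f$ are multiples of $2^{-p}$, for some $p=O(\log m)$.

For $k=p,\dots,1$, consider the edges whose flow is an odd multiple of $2^{-k}$. As $d$ is integral, they form a subgraph with even degrees. Split it into edge-disjoint cycles, and send $2^{-k}$ around each cycle in a direction that does not increase $\hat c$. Such a direction exists by linearity, because no entry crosses an integer.

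We end with an integral flow $f'$ that routes $d$, has entries in $[-1,U+1]$, and satisfies $\hat c(f')\le F$. If $f'$ violated a capacity constraint, then $\hat c(f')\ge\Lambda-mU(U+1)>U\ge F$. So $f'$ is feasible, and $c^\top f'\le F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:no}, the algorithm reads another edge only while no flow of cost at most $F$ is feasible. By Lemma~\ref{lem:round}, its output is such a flow. That flow is integral, so it avoids the added edges. It remains to bound the time.

Let an edge of $G$ have height $1$, and let any other link have height one more than its higher half. Nested links share an edge, so all heights are at most $\kappa$. Consider the nonnegative quantity
\[
\sum_{s\in\cL}\operatorname{height}(s)\,|h(s)|\,\ell(s),
\]
which starts at $0$. A step raises it by at most $\kappa\epsilon$. Flushing $s$ lowers it by at least $|h(s)|\ell(s)$, because the lengths of the halves add up to $\ell(s)$. Refreshing $e$ lowers it by at least $|h(e)|\ell(e)$. So Line~\ref{ln:settle} handles at most $\kappa$ full links per step on average, and $O(\kappa^4m\log m)$ in total by Lemma~\ref{lem:steps}.

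Arrivals and halvings cause $O(m\log m)$ further updates to the data structure. Each update takes amortized time $\kappa$. Up to a logarithmic factor, this also pays for flushing the links that leave $\cL$, in reverse order of creation, and for flushing all links at the end to obtain $f$. The total time is $\kappa^5m\log^{O(1)}m=m\cdot2^{O(\log^{5/6}m)}$.
\end{proof}

\end{document}
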